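\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\dbar}{\bar\partial}
\newcommand{\di}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[$L^p$ and H\"older estimates in $\C^2$]{$L^p$ and H\"older Estimates for the $\dbar$-Neumann Problem on Pseudoconvex Domains in $\C^2$}
\author{Claude}
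\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $\dbar$-Neumann operator $N$, the canonical solution $K$ and the Bergman projection $B$ on smoothly bounded pseudoconvex domains in $\C^2$, with no assumption on the type of the boundary. Let $\delta$ be the boundary distance. On every such domain, $N$ is bounded on $L^p(\delta^{p-2})$ for $1<p<\infty$, $K$ is bounded there for $1<p\le2$, and the Bergman kernel satisfies an $L^1$ estimate of Forelli--Rudin type up to a factor $\delta^{-\ve}$.

We deduce that in $\C^2$ the $L^2$ theory controls the $L^p$ and H\"older theory. If $B$ preserves the $L^2$ Sobolev spaces, then $N$ is bounded on $L^p$ for $1<p<\infty$, $K$ is bounded on $L^p$ for $1<p\le2$, and $B$ and $K$ satisfy H\"older estimates with arbitrarily small loss.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\C^2$ be a bounded pseudoconvex domain, and let $N$ be its $\dbar$-Neumann operator on $(0,1)$-forms. The canonical solution operator and the Bergman projection are
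\[ K=\dbar^*N,\qquad B=I-K\dbar . \]
All three are bounded on $L^2$, and on smooth domains they have an extensive theory in the $L^2$ Sobolev spaces $W^k$ (see \cite{St10}). Their behavior in other norms has been understood only under strong geometric hypotheses. The following results describe the situation.
\begin{itemize}
\item On domains of finite type in $\C^2$, sharp H\"older, $L^p$ and kernel estimates are due to Fefferman and Kohn \cite{FK88}, McNeal \cite{Mc89}, Nagel, Rosay, Stein and Wainger \cite{NRSW89}, and Chang, Nagel and Stein \cite{CNS92}.

\item In infinite type, estimates are known on special classes, such as the convex domains in \cite{HKR14}. Berndtsson \cite{Be93} found a smooth complete Hartogs domain in $\C^2$ without sup-norm estimates for $\dbar$, and Forn\ae ss and Sibony \cite{FS93} showed that $L^p$ estimates can fail for $p>2$. On the worm domain, $B$ does not even preserve $C^\infty(\bar\Omega)$ \cite{Ba92,Ch96}.

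\item On Hartogs triangles, which are not smooth, the range of $p$ is restricted. See Khanh and Nguyen \cite{KhNg26} and Remark \ref{rem:hartogs} below.

\item In $\C^3$, Du \cite{Du26} recently showed that sup-norm estimates fail on a real-analytic domain of finite type.
\end{itemize}

Our first result gives $L^p$ estimates on \emph{all} smooth pseudoconvex domains in $\C^2$. We write $\delta$ for the distance to $b\Omega$.

\begin{theorem}\label{thm:Lp}
Let $\Omega\subset\C^2$ be a bounded pseudoconvex domain with $C^\infty$ boundary. Then
\begin{itemize}
\item[(i)] $N$ is bounded on $L^p(\Omega,\delta^{p-2})$ for $1<p<\infty$;
\item[(ii)] $K$ is bounded on $L^p(\Omega,\delta^{p-2})$ for $1<p\le 2$.
\end{itemize}
\end{theorem}

By \cite{DF77}, there are $\eta\in(0,1)$ and a smooth defining function $r$ such that $-(-r)^\eta$ is strictly plurisubharmonic in $\Omega$. We fix such $r$ and $\eta$.

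\begin{corollary}\label{cor:near2}
On every such domain, $K$ is bounded on $L^p(\Omega)$ for $\frac{2+\eta}{1+\eta}<p\le2$.
\end{corollary}

The second result is a pointwise estimate of the same generality.

\begin{theorem}\label{thm:kernel}
Let $\Omega$ be as in Theorem \ref{thm:Lp}, and let $\ve>0$. There is $C_\ve$ such that, for all $z\in\Omega$,
\[ |Kf(z)|+|Bg(z)|\le C_\ve\,\delta(z)^{-\ve}\qquad\text{whenever}\quad |f|+|g|\le\frac{\delta(z)}{\delta(z)+\delta}\ \text{ on }\Omega . \]
In particular, the Bergman kernel satisfies
\[ \int_\Omega\frac{|B(z,w)|}{\delta(z)+\delta(w)}\,dV(w)\le C_\ve\,\delta(z)^{-1-\ve}. \]
\end{theorem}

The domain is called \emph{exactly regular} if $B$ is bounded on $W^k(\Omega)$ for every $k\ge0$. By Boas and Straube \cite{BS90} (see also \cite[Chapter 5]{St10}), the same then holds for $N$, $K$ and $K^*$. This class contains the domains with a defining function plurisubharmonic on the boundary \cite{BS91}, the complete Hartogs domains \cite{BS89}, and the domains on which $N$ is compact \cite{KN65}. For such domains, Sobolev embedding gives H\"older estimates with a loss of two derivatives. Our main result reduces this loss to an arbitrarily small one.

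\begin{theorem}\label{thm:main}
Let $\Omega$ be as in Theorem \ref{thm:Lp} and exactly regular. Let $T$ be $B$ or $K$. Then
\begin{itemize}
\item[(i)] $N$ is bounded on $L^p(\Omega)$ for $1<p<\infty$, and $K$ is bounded on $L^p(\Omega)$ for $1<p\le2$;
\item[(ii)] $T:\Lambda^s(\Omega)\to\Lambda^{s-\ve}(\Omega)$ is bounded for $0<\ve<s<\infty$;
\item[(iii)] $|Th|\le C_\ve\delta^{-\ve}\|h\|_{L^\infty}$ for every $\ve>0$, and $T:L^p(\Omega)\to L^{\tilde p}(\Omega)$ is bounded for $1<\tilde p<p\le\infty$.
\end{itemize}
\end{theorem}

The worm shows that (ii) needs a hypothesis on $\Omega$. Berndtsson's domain is exactly regular, so (iii) is false for $K$ with $\ve=0$. The restriction to $\C^2$ is also necessary: on Du's domain there are uniformly bounded closed forms $f_k$ whose solutions reach size $ck^{1/320}$ at points with $\delta\sim1/k$ \cite[Section 2]{Du26}. We do not decide whether the loss in (ii) is necessary.

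The model for Theorem \ref{thm:Lp} is the one-variable theory with subharmonic weights \cite{FS91,Be92}, especially Berndtsson's idea of estimating the minimal solution through a differential inequality for the dual variable. We prove an integrated inequality of this kind for the tangential component of a form, along a vector field that follows the Levi foliation wherever the boundary is flat. The weight $\delta^{p-2}$ makes the lower order terms vanish at all weakly pseudoconvex points. For Theorem \ref{thm:kernel}, we use this global estimate at a scale where the boundary is nearly flat. At finer scales the boundary is uniformly of finite type, and we use Kerzman's argument \cite{Ke72} with the scaling of \cite{Ca89,Mc89,NRSW89}.

Section 2 contains the basic a priori estimate. Theorems \ref{thm:Lp}, \ref{thm:kernel} and \ref{thm:main} are proved in Sections 3, 4 and 5. The Appendix collects the facts that we need about the Dirichlet problem.

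From now on $\Omega$ is as in Theorem \ref{thm:Lp}, scaled so that $\delta\le1$, and $\rho$ is a smooth defining function equal to the signed distance near $b\Omega$. We write $\lesssim$ for inequalities up to constants independent of the data, $\Lambda^s$ for the H\"older--Zygmund spaces, and $\cL^p=L^p(\Omega,\delta^{p-2}dV)$. Under the $L^2$ pairing, the dual of $\cL^p$ is $\cL^{p'}$, where $p'=p/(p-1)$. Boundedness of an operator always refers to an estimate for data that also lie in $L^2$. We identify $\alpha=\sum\alpha_jd\bar z_j$ with the vector field $\sum\alpha_j\di_j$. Thus $\dbar^*\alpha=-\dv\alpha$, and a form smooth on $\bar\Omega$ lies in $\Dom\dbar^*$ exactly when $\alpha\rho=0$ on $b\Omega$. We put
\[ |\alpha|_*=|\alpha|+|\alpha\rho|/\delta . \]

\section{An a priori estimate for smooth forms}

Fix $2<q_0\le q<\infty$, and let
\[ \Phi(x)=\min\{x^q,x^{q_0}\},\qquad \phi(x)=\frac{\Phi(x)}{x^2},\qquad \Psi(x)=\int_0^xt\phi(t)\,dt, \]
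\[ d\mu=\delta^{-2}dV,\qquad [h]=\int_\Omega\Phi(\delta|h|)\,d\mu . \]
If $q_0=q$, then $[h]=\|h\|^q_{\cL^q}$. The second exponent serves only to remove an interior term in Section 3. The function $\phi$ is increasing, $\Psi$ is convex, $\Phi/q\le\Psi\le\Phi/q_0$, and $\Phi(tx)\le\max\{t^q,t^{q_0}\}\Phi(x)$. Distinguishing cases according to the size of $y/x$, we get
\begin{equation}\label{young}
\phi(x)(xy+y^2)\le\ve\Phi(x)+C_\ve\Phi(y),\qquad \phi(x)xy\le\ve\Phi(y)+C_\ve\Phi(x).
\end{equation}
If $c\in C^\infty(\bar\Omega)$ vanishes on $b\Omega$ and $\Delta c=\dv F+h$, then
\begin{equation}\label{dirichlet}
[\nabla c]+[c/\delta]\lesssim[F]+[\delta h].
\end{equation}
To see this, split $F$ according to whether $\delta|F|\le1$, and $h$ according to whether $\delta^2|h|\le1$. Then apply Lemma \ref{lem:dirichlet} in $\cL^q$ to the small parts and in $\cL^{q_0}$ to the large parts.

On a collar $\{\delta\le2\delta_0\}$ where $\rho=-\delta$, put $\nu_j=2\dbar_j\rho$ and
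\[ \nu=\nu_1\di_1+\nu_2\di_2,\qquad L=\bar\nu_2\di_1-\bar\nu_1\di_2 . \]
This frame is unitary, $L\rho=0$, $\nu\rho=1/2$, and $\di_n=\nu+\bar\nu$ is the outer normal derivative. Subscripts on a vector field denote its coefficients. Define
\[ X=L+\kappa\rho\nu,\qquad\kappa=-2\sum\bar\nu_j\,\bar\nu(L_j),\qquad \omega_j=\bar\nu_j-\kappa\rho\bar L_j . \]
Then $X\rho=\kappa\rho/2$, $\sum\omega_jX_j=0$ and $\sum\omega_j\nu_j=1$. The boundary values of $\kappa$ are characterized by
\begin{equation}\label{kappa}
\sum\omega_j\,\bar\nu(X_j)=0\quad\text{on }b\Omega .
\end{equation}
Let $A=\dv X-\kappa/2$, and let $e=\dv X-\kappa$ be the divergence of $X$ with respect to $\mu$. The operators $Z=X+A$ and $Z'=\bar X-\bar A$ satisfy
\begin{equation}\label{Zid}
Z(\delta a)=\delta\dv(aX),\qquad X|v|^2=\bar v\,Zv+v\,\overline{Z'v}.
\end{equation}
Their formal adjoints in $L^2(\mu)$ are $Z^*=-Z'-\bar e$ and $Z'^*=-Z-e$. Hence
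\begin{equation}\label{comm}
Z^*Z-Z'^*Z'=W+V,\qquad W=X\bar X-\bar XX-\bar eX+e\bar X,\quad V=-2\re(\bar XA+\bar eA).
\end{equation}
The vector field $W$ is purely imaginary, so $W=\xi X-\bar\xi\bar X+\sigma\nu-\bar\sigma\bar\nu$, where
\begin{equation}\label{W10}
\xi X_j+\sigma\nu_j=-(\bar X+\bar e)X_j,\qquad \sigma=-\sum\omega_j\bar XX_j .
\end{equation}
On $b\Omega$ we have $\sigma=2\sum\rho_{j\bar k}L_j\bar L_k\ge0$. Let $\ell$ be the extension of $\sigma|_{b\Omega}$ that is constant along normals. Let $\Sigma=\{z\in b\Omega:\ell(z)=0\}$ be the set of weakly pseudoconvex points.

\begin{lemma}\label{lem:flat}
The functions $\xi$, $V$ and $\di_n\sigma$ vanish on $\Sigma$.
\end{lemma}

\begin{proof}
At a boundary point, these functions depend only on the $3$-jet of $\rho$. At a point of $\Sigma$, the Levi form vanishes together with its differential, since it is nonnegative. Choose holomorphic coordinates there in which $b\Omega$ is a graph $\re\zeta_2=\psi(\zeta_1,\im\zeta_2)$ and the cubic Taylor polynomial of $\psi$ is divisible by $|\zeta_1|^2$. The vanishing of the Levi form and its differential forces this polynomial to be zero. So $b\Omega$ agrees to third order with a hypersurface $M=\{\re h=0\}$, where $h$ is holomorphic and $dh\neq0$. The two signed distance functions have the same $3$-jet, and it suffices to treat $M$.

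The field $H=(\di_2h)\di_1-(\di_1h)\di_2$ is holomorphic, with $\dv H=0$ and $Hh=0$. It is tangent to $M$, so $\lambda H=L+\kappa'\rho\nu$ for smooth functions $\lambda\ne0$ and $\kappa'$. Since $\bar\nu(\lambda H_j)=(\bar\nu\lambda)H_j$, the field $\lambda H$ satisfies \eqref{kappa}. Thus $\kappa'=\kappa$ on $M$. Replacing $\kappa$ by $\kappa'$ changes $X_j$, $\omega_j$ and $\sigma$ by smooth multiples of $\rho^2$, and it changes $A$, $e$, $\xi$ and $V$ by smooth multiples of $\rho$. We may therefore assume $X=\lambda H$.

Now \eqref{W10} gives $\sigma\equiv0$ and $\xi=-\bar X\log\lambda-\bar e$. We have $\dv X=X\log\lambda$. The smooth function $|\rho/\re h|$ equals $1/|H|=|\lambda|$ on $M$, and $X\re h=0$. Hence $\kappa/2=X\log|\lambda|$ on $M$, and there
\[ e=-X\log\bar\lambda,\qquad A=iX\theta,\quad\text{with }\theta=\arg\lambda . \]
It follows that $\xi=0$ and $W=0$ on $M$. Finally, $V=iW\theta=0$ on $M$.
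\end{proof}

\begin{proposition}\label{prop:apriori}
There are $C,t>0$ with the following property. If $\alpha,f,g$ are smooth on $\bar\Omega$, $\alpha\in\Dom\dbar^*$ and $\dbar(\dbar^*\alpha-g)=f$, then
\[ [\,|\alpha|_*]\le C\big([f]+[g]+[\dbar\alpha]+[\one_{\{\delta\ge t\}}\alpha]\big). \]
If smooth pseudoconvex domains $\Omega_j$ converge to $\Omega$ in $C^\infty$, then $C$ and $t$ can be chosen to work on $\Omega_j$ for all large $j$.
\end{proposition}

\begin{proof}
Put $\cD=[f]+[g]+[\dbar\alpha]$ and $\cD_t=\cD+[\one_{\{\delta\ge t\}}\alpha]$.

\smallskip\noindent\emph{Step 1: Reductions.}
We have $-\frac14\Delta\alpha=f+\dbar g+\vartheta\dbar\alpha$, where $\vartheta$ is the formal adjoint of $\dbar$. Also, $\Delta(\gamma\alpha_j)=\gamma\Delta\alpha_j+2\dv(\alpha_j\nabla\gamma)-\alpha_j\Delta\gamma$. Suppose that $\gamma_1,\gamma_2$ are fixed smooth functions, supported in a set $S$, such that $c=\sum\gamma_j\alpha_j$ vanishes on $b\Omega$. Then \eqref{dirichlet} gives
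\begin{equation}\label{components}
[\nabla c]+[c/\delta]\lesssim\cD+[\one_S\alpha].
\end{equation}
In particular, $[\one_{\{\delta\ge2t\}}\nabla\alpha]\le C_t\cD_t$. We can therefore multiply $\alpha$ by a cutoff and absorb the change of $\dbar^*\alpha$ into $g$. So we assume that $\alpha$ is supported in $\{\delta<\delta_0\}$. Write
\[ \alpha=aL+c\nu=aX+b\nu,\qquad v=\delta a . \]
Both $c$ and $b=\sum\omega_j\alpha_j$ vanish on $b\Omega$. Below, $\Phi$, $\phi$ and $\Psi$ are evaluated at $|v|$ unless indicated otherwise. Set
\[ E_1=\int\phi\,\big(|Zv|^2+|Z'v|^2\big)d\mu,\qquad E_2=\int\frac\ell\delta\,\Phi\,d\mu,\qquad\cE=E_1+E_2+[\alpha]. \]
These are finite because $q>2$. Call a quantity \emph{negligible} if for every $\ve>0$ its modulus is at most $\ve\cE+C\cD_t$, with $C$ and $t$ depending on $\ve$. By \eqref{components}, it suffices to prove that $\cE$ is negligible.

Since $\dbar_1\alpha_2-\dbar_2\alpha_1=\dv(c\bar L)-\dv(a\bar\nu)$, we have $|\bar\nu a|\lesssim|\dbar\alpha|+|\nabla c|+|\alpha|$. Thus \eqref{components} shows that
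\begin{equation}\label{controlled}
[h]\lesssim\cE+\cD\qquad\text{for }h=\alpha,\ \ c/\delta,\ \ \nabla b,\ \ \delta\nabla a,\ \ \bar\nu a .
\end{equation}
We record two sources of negligible terms.
\begin{itemize}
\item[(a)] For each $h$ in \eqref{controlled}, $[\delta h]$ is negligible. Indeed, $[\delta h]\le(2t)^{q_0}[h]+C_t\cD_t$ for small $t$.
\item[(b)] If $\gamma$ is continuous on the closed collar and vanishes on $\Sigma$, then $\int|\gamma|\Phi\,d\mu$ is negligible. Indeed, by compactness,
\begin{equation}\label{modulus}
|\gamma|\le\ve+C_\ve(\ell+\delta),
\end{equation}
and $\int(\ell+\delta)\Phi\,d\mu\le t\cE+C\cD_t$.
\end{itemize}

\smallskip\noindent\emph{Step 2: $[\nabla b]+[b/\delta]$ is negligible.}
We have
\[ \Delta b=\sum_j\Big(\omega_j\Delta\alpha_j+4\big(L\omega_j\,\bar L\alpha_j+\bar L\omega_j\,L\alpha_j+\nu\omega_j\,\bar\nu\alpha_j+\bar\nu\omega_j\,\nu\alpha_j\big)+\alpha_j\Delta\omega_j\Big). \]
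Insert $\alpha_j=aX_j+b\nu_j$. The coefficient of $\nu a$ is $4\sum X_j\bar\nu(\omega_j)=-4\sum\omega_j\bar\nu(X_j)$, which is $O(\delta)$ by \eqref{kappa}. Hence
\[ \Delta b=\sum\omega_j\Delta\alpha_j+\gamma_1Xa+\gamma_2\bar Xa+O\big(\delta|\nabla a|+|\bar\nu a|+|\nabla b|+|\alpha|\big) \]
with $\gamma_1,\gamma_2$ smooth. When we apply \eqref{dirichlet}, the first term contributes $O(\cD)$ and the last is negligible by (a).

It remains to treat terms $\gamma Ya$, where $\gamma$ is smooth and $Y$ is $\re X$ or $\im X$, cut off between $\delta=\delta_0$ and $\delta=2\delta_0$. The field $Y$ is tangent to $b\Omega$, so its flow $\varphi_s$, $0\le s\le1$, distorts $\delta$ and $\mu$ by bounded factors. For $x\in\C$, let $J(x)=\phi(|x|)^{1/2}x$. Since $\phi$ is increasing,
\[ \re\big((J(x)-J(y))\overline{(x-y)}\big)\ge\tfrac12\big(\phi(|x|)^{1/2}+\phi(|y|)^{1/2}\big)|x-y|^2 . \]
Thus $\Phi(|x-y|)\lesssim|J(x)-J(y)|^2$, and
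\[ \int\Phi(|v\circ\varphi_s-v|)\,d\mu\lesssim s^2\int|YJ(v)|^2d\mu\lesssim s^2\int\phi\,|Yv|^2d\mu\lesssim s^2\cE . \]
Let $v_s=s^{-1}\int_0^sv\circ\varphi_{s'}\,ds'$, and split $a=a'+a''$ with $a''=v_s/\delta$. Jensen's inequality for $\Psi$ gives $[a']\lesssim s^2\cE$. So the term $\gamma Ya'=\dv(\gamma a'Y)-a'\dv(\gamma Y)$ contributes $O(s^2\cE)$ in \eqref{dirichlet}. Since $Yv_s=(v\circ\varphi_s-v)/s$, we also have $[\delta Ya'']\le C_s[\delta\alpha]$, which is negligible for each fixed $s$. As $s$ is arbitrary, the claim follows.

\smallskip\noindent\emph{Step 3: $E_1+E_2$ is negligible.}
Let
\[ I=\re\int Zv\,\overline{Z(\phi v)}\,d\mu,\qquad I'=\re\int Z'v\,\overline{Z'(\phi v)}\,d\mu . \]
Test the equation against the field $\beta=\phi aX$, which is continuous on $\bar\Omega$, lies in $W^{1,1}$ and vanishes on $b\Omega$. This gives
\[ \int\big(\dv(aX)+\dv(b\nu)+g\big)\,\overline{\dv\beta}\,dV=\int\langle f,\beta\rangle\,dV . \]
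By \eqref{Zid}, $|\delta\dv\beta|=|Z(\phi v)|\lesssim\phi\,(|Zv|+|Z'v|)$. The Cauchy--Schwarz inequality and \eqref{young} now give
\[ |I|\le\ve\cE+C_\ve\big([\dv(b\nu)]+[g]+[f]\big). \]
So $I$ is negligible, by Step 2. Next, \eqref{Zid} and the monotonicity of $\phi$ give
\begin{equation}\label{sum}
I+I'=E_1+\re\int X|v|^2\,\bar X\phi\,d\mu\ge E_1 .
\end{equation}
Since $X$ is tangent to $b\Omega$, \eqref{comm} gives $I-I'=\re\int\phi\,\bar v\,(Wv+Vv)\,d\mu$. Write $\sigma=\ell+\rho\sigma_1$. By Lemma \ref{lem:flat}, the function $\gamma=|\xi|+|V|+|\sigma_1|+\ell$ vanishes on $\Sigma$. The quantity $(\sigma\nu-\bar\sigma\bar\nu)\delta$ is purely imaginary, and $\nu-\bar\nu=\di_n-2\bar\nu$. Therefore
\[ I-I'=\int\ell\phi\,\re(\bar a\,\di_na)\,dV+O\Big(\int\gamma\phi\,|v|\big(|v|+|Zv|+|Z'v|+\delta|\bar\nu a|+\delta^2|\nabla a|\big)d\mu\Big). \]
By \eqref{young} and \eqref{controlled}, the error is at most $\ve(\cE+\cD)+C_\ve\int\gamma\Phi\,d\mu$, so it is negligible by (b). For the main term, use $\phi\re(\bar a\,\di_na)=\delta^{-2}\di_n\Psi+\delta^{-3}\Phi$ and integrate by parts. There is no boundary term, since $\delta^{-2}\Psi=O(\delta^{q-2})$. We obtain
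\[ \int\ell\phi\,\re(\bar a\,\di_na)\,dV=\int\frac\ell\delta\,(\Phi-2\Psi)\,d\mu-\int\ell\,\Psi\,\Delta\rho\,d\mu . \]
The first integral is at least $(1-2/q_0)E_2$, and the second is negligible by (b). Adding \eqref{sum}, we find that $E_1+(1-2/q_0)E_2$ is at most $2I$ plus negligible terms.

\smallskip\noindent\emph{Step 4: $[\alpha]$ is negligible.}
By \eqref{W10} and Lemma \ref{lem:flat}, the function
\[ \Theta=(\bar X+\bar e)X|z|^2=|X|^2-\sum(\xi X_j+\sigma\nu_j)\bar z_j \]
equals $1$ on $\Sigma$. Moreover,
\[ \Big|\int\Theta\,\Phi\,d\mu\Big|=\Big|\int X|z|^2\,\bar X\Phi\,d\mu\Big|\lesssim E_1^{1/2}\cE^{1/2}. \]
By Step 3 and (b), $[a]=\int\Phi\,d\mu$ is negligible. So is $[c]$, by (a). This proves the estimate.

The constants depend only on bounds for the geometry of $b\Omega$ and on finitely many inequalities of the form \eqref{modulus}. For large $j$, these inequalities hold on $\Omega_j$ with $2\ve$ in place of $\ve$. This proves the last assertion.
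\end{proof}

\section{Proof of Theorem \ref{thm:Lp}}

Let $g\in L^2$, and let $f\in L^2$ be a $\dbar$-closed $(0,1)$-form. Then $\alpha=Nf+K^*g$ is the unique form with
\begin{equation}\label{system}
\alpha\in\Dom\dbar^*,\qquad\dbar\alpha=0,\qquad\dbar(\dbar^*\alpha-g)=f .
\end{equation}
It satisfies $\dbar^*\alpha-g=Kf-Bg$ and $\Delta\alpha=-4(f+\dbar g)$. We prove the following more precise statement.

\begin{theorem}\label{thm:dual}
Let $2<q<\infty$. If $f,g\in L^2\cap\cL^q$ and $\dbar f=0$, then the solution of \eqref{system} satisfies
\[ \big\||\alpha|_*\big\|_{\cL^q}\lesssim\|f\|_{\cL^q}+\|g\|_{\cL^q}. \]
\end{theorem}

We first need a uniqueness lemma. It rests on the $\di\dbar$-Bochner identity of Siu \cite{Si82}.

\begin{lemma}\label{lem:unique}
Suppose that $\alpha$ is smooth in $\Omega$, $\dbar\alpha=0$, $\dv\alpha$ is holomorphic, and $\int|\alpha|_*^2\,\delta^\eta dV<\infty$. Then $\alpha=0$.
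\end{lemma}

\begin{proof}
The hypotheses give $\sum\di_j\dbar_k(\alpha_j\bar\alpha_k)=|\dv\alpha|^2+\sum|\dbar_k\alpha_j|^2\ge0$. Let $\psi=(-r)^\eta$. Choose a smooth convex $\chi$ with $\chi=0$ on $[0,t]$, $\chi'=1$ on $[2t,\infty)$ and $\chi''\lesssim1/t$. Integrating the inequality against the compactly supported function $\chi(\psi)$, we get
\[ \int\chi'(\psi)\sum(-\psi)_{j\bar k}\alpha_j\bar\alpha_k\,dV\le\int\chi''(\psi)|\alpha\psi|^2dV\lesssim\int_{\{\psi\le2t\}}|\alpha|_*^2\,\delta^\eta dV . \]
The right side tends to $0$ with $t$, and $-\psi$ is strictly plurisubharmonic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
We claim that for each $q_0\in(2,q]$ there is a compact set $S\subset\Omega$ such that
\begin{equation}\label{withS}
[\,|\alpha|_*]\lesssim[f]+[g]+[\one_S\alpha].
\end{equation}
Since $-\log\delta$ is plurisubharmonic, the domains $\Omega_j=\{\delta>j^{-1}e^{|z|^2}\}$ are strictly pseudoconvex for large $j$. They converge to $\Omega$ in $C^\infty$. Let $f_j,g_j$ be mollifications within $1/j$ of $f,g$ in $L^q(\Omega_j)$, and let $\alpha^j$ solve \eqref{system} on $\Omega_j$ with these data. By Kohn's regularity theorem, $\alpha^j\in C^\infty(\bar\Omega_j)$.

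By H\"ormander's estimate, $\alpha^j$ and $\dbar^*\alpha^j$, extended by zero, are bounded in $L^2(\Omega)$. Every weak limit solves \eqref{system}, so $\alpha^j\to\alpha$ weakly. Interior elliptic estimates bound $\alpha^j$ in $W^{1,q}_{\rm loc}$, so the convergence also holds in $L^q_{\rm loc}$. The expression $\delta^{-2}\Phi(\delta x)$ increases with $\delta$, so the quantities $[\,\cdot\,]$ for $\Omega_j$ are at most those for $\Omega$. Proposition \ref{prop:apriori} and Fatou's lemma now give \eqref{withS}.

Choose $q_0\in(2,q]$ with $\eta q_0>q_0-2$. By H\"older's inequality, $\cL^{q_0}\subset L^2(\Omega,\delta^\eta)$. Take $S$ so that \eqref{withS} holds both for this $q_0$ and for $q_0=q$. In view of the second case, it suffices to show that $\|\alpha\|_{L^q(S)}\lesssim\|f\|_{\cL^q}+\|g\|_{\cL^q}$.

If this fails, there are solutions $\alpha^k$ with $\|\alpha^k\|_{L^q(S)}=1$ whose data tend to $0$ in $\cL^q$. They are bounded in $\cL^q$ by \eqref{withS}, and hence in $W^{1,q}_{\rm loc}$. A subsequence converges in $L^q_{\rm loc}$ to a form $\alpha\ne0$ with $\dbar\alpha=0$ and $\dbar\dv\alpha=0$. This form is harmonic, so it is smooth in $\Omega$. Apply \eqref{withS} to $R\alpha^k$, where $R>0$, and let $k\to\infty$. We obtain
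\[ [R|\alpha|_*]\lesssim[R\one_S\alpha]\lesssim R^{q_0}. \]
Dividing by $R^{q_0}$ and letting $R\to\infty$ shows that $|\alpha|_*\in\cL^{q_0}$. This contradicts Lemma \ref{lem:unique}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
The case $p=2$ is classical. For $q>2$, Theorem \ref{thm:dual} and Lemma \ref{lem:closed} show that $N$ and $K^*$ are bounded on $\cL^q$. Since $N$ is self-adjoint, duality gives the remaining cases.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:near2}]
For $0<s<\eta$ and $t>0$, the bounded function $\varphi=-\frac s\eta\log((-r)^\eta+t)$ satisfies $i\di\varphi\wedge\dbar\varphi\le\frac s\eta\,i\di\dbar\varphi$. By Berndtsson and Charpentier \cite{BC00}, this inequality implies that $B$ is bounded on $L^2(e^{\pm\varphi})$, with a bound depending only on $s/\eta$.

For closed $f\in L^2$, let $u$ be H\"ormander's solution of $\dbar u=f$ for the weight $\varphi+|z|^2$. Then $u\in L^2$, so $Kf=u-Bu$. Letting $t\to0$ and using Lemma \ref{lem:closed}, we see that $K$ is bounded on $L^2(\Omega,\delta^s)$. Stein--Weiss interpolation with $\cL^{p_0}$, $1<p_0<2$, gives boundedness on an unweighted space $L^p$. Its exponent tends to $\frac{2+s}{1+s}$ as $p_0\to1$. Let $s\to\eta$ and interpolate with $L^2$.
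\end{proof}

\begin{remark}\label{rem:hartogs}
The identity $Kf=u-Bu$ needs $u\in L^2$. On the Hartogs triangle $\{|z_1|<|z_2|<1\}$, let $u_t=\chi(|z_2|/t)z_2^{-2}$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Since $z_2^{-2}\notin L^2$, rotational symmetry gives $Bu_t=0$, so $u_t=K\dbar u_t$. We have $\|u_t\|_{L^p}\gtrsim1$ and $\|\dbar u_t\|^p_{L^p}\lesssim t^{4-3p}$. Hence $K$ is unbounded on $L^p$ for $p<4/3$. In this range, the operator $(I-B)T_p$ of \cite[Theorem 1.2]{KhNg26} therefore does not agree with $K$ on $L^2$ data.
\end{remark}

\section{Proof of Theorem \ref{thm:kernel}}

Fix an integer $m\ge2$ and a point $z\in\Omega$ near $b\Omega$. Following \cite{Ca89}, we center coordinates at the boundary point closest to $z$, make a unitary change, and add to the second coordinate a polynomial in the first. This gives coordinates $\zeta$ in which $z=(0,-\delta(z))$ and
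\[ \rho=\re\zeta_2+\sum_{\substack{j,k\ge1\\ j+k\le m}}a_{jk}\zeta_1^j\bar\zeta_1^k+O\big(|\zeta_1|^{m+1}+|\zeta_2||\zeta|\big). \]
The change preserves volume, and all bounds are uniform in $z$. For $d>0$, define $\tau=\tau(d)$ by $d=\sum|a_{jk}|\tau^{j+k}+\tau^{m+1}$. Put
\[ x=(\zeta_1/\tau,\zeta_2/d),\qquad Q_d=\{|x|<1\},\qquad D_d=\Omega\cap Q_d,\qquad\rho_d=\rho/d . \]
Fix a small constant $d^*$. For $d\le d^*$ we have $\tau(2d)\sim\tau(d)\gtrsim d^{1/2}$, and so $|Q_d|\gtrsim d^3$. As functions of $x$, the $\rho_d$ are bounded in $C^\infty$ on the closed unit ball, and $\di\rho_d/\di\re x_2\ge1/2$. The length of a vector field $\alpha$ in the coordinates $x$ is denoted by $|\alpha|_d$. From $\alpha\rho/d=\sum(\di\rho_d/\di x_j)\,\alpha x_j$ and $\delta\lesssim d$ we get
\begin{equation}\label{rescaled}
|\alpha|_d\lesssim|\alpha|/\tau+|\alpha\rho|/d\lesssim|\alpha|_*/\tau\qquad\text{on }D_d .
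\end{equation}

Call the scale $d$ \emph{curved} if $d\le d^*$ and $\tau^{m+1}\le d/2$. For such $d$, the Taylor polynomial of $\rho_d(x_1,0)$ of degree $m$ has only mixed terms, and the moduli of its coefficients sum to at least $1/2$. The functions $\rho_d$ with $d$ curved thus lie in a $C^\infty$-compact family of defining functions of pseudoconvex hypersurfaces of type at most $m$ at $0$. So there is a fixed ball $\BB_{8c}=\{|x|<8c\}$, with $8c<1$, in which the commutators of length at most $m$ of the complex tangential fields span the tangent space uniformly.

Kohn's subelliptic estimate \cite{Ko72} therefore holds in $\BB_{8c}$ with uniform constants, as in \cite{Mc89,NRSW89}. The local regularity theorem of Kohn and Nirenberg \cite{KN65} then gives the following statement, in which all operators and norms refer to the coordinates $x$. Let $U'\Subset U\subset\BB_{8c}$ be open. If $\beta\in\Dom\Box$ on $D_d$ and $\Box\beta=0$ in $U\cap D_d$, then $\beta$ is smooth on $U\cap\bar D_d$ and
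\begin{equation}\label{local}
\|\beta\|_{C^1(U'\cap D_d)}\le C_{U,U'}\|\beta\|_{L^2(U\cap D_d)} .
\end{equation}
This result is local, so the corners of $D_d$ on the unit sphere play no role.

\begin{lemma}\label{lem:kerzman}
Let $d\le d^*$. Suppose that $d$ is curved and $\delta(z)\le cd$, or that $\delta(z)=cd$. Let $u\in L^2(D_d)$ be holomorphic, and let $\alpha$ be an $L^2$ vector field of type $(1,0)$ with
\begin{equation}\label{weakdiv}
\int_{D_d}u\bar h\,dV=\int_{D_d}\alpha(\bar h)\,dV
\end{equation}
for all $h\in C^\infty(\bar D_d)$ with compact support in $Q_d$. Then
\[ |u(z)|\lesssim\frac1{|Q_d|}\int_{D_d}|\alpha|_d\,dV . \]
\end{lemma}

\begin{proof}
The coordinates $x$ have constant Jacobian, so \eqref{weakdiv} holds in them. We work in these coordinates. Let $\theta\in C_c^\infty(D_d\cap\BB_{2c})$ be nonnegative, radial about $z$, and of integral $1$. Then $u(z)=\langle u,\theta\rangle$. If $\delta(z)=cd$, we can choose $\theta$ with uniformly bounded gradient and take $h=\theta$.

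Suppose that $d$ is curved. Let $N_d$ be the $\dbar$-Neumann operator of the pseudoconvex set $D_d$. Its $L^2$ norm is uniformly bounded, because $D_d$ has diameter at most $2$. Put $\beta=N_d\dbar\theta$ and $U=\{3c<|x|<8c\}$. If $\psi$ is supported in $U$, then \eqref{local} on $\BB_{3c}$ gives
\[ |\langle\beta,\psi\rangle|=|\langle\theta,\dbar^*N_d\psi\rangle|\lesssim\|N_d\psi\|_{C^1(\BB_{2c}\cap D_d)}\lesssim\|\psi\|_{L^2}. \]
Hence $\|\beta\|_{L^2(U\cap D_d)}\lesssim1$. By \eqref{local} on $U$, the form $\beta$ is bounded in $C^1$ where $4c<|x|<7c$.

Let $\chi\in C_c^\infty(\BB_{7c})$ equal $1$ on $\BB_{5c}$. The function $F=\theta-\dbar^*\beta$ is holomorphic, and
\[ h:=\theta-\dbar^*(\chi\beta)=\chi F+\beta(\chi) \]
is an admissible test function. On the support of $\nabla\chi$ we have $F=-\dbar^*\beta$, so $|\dbar h|\lesssim1$ everywhere. Since $u$ is holomorphic, $u(z)=\langle u,\theta\rangle=\langle u,h\rangle$. Now apply \eqref{weakdiv}.
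\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
Fix $q>4$. The hypothesis gives
\begin{equation}\label{datanorms}
\|f\|_{L^q}+\|g\|_{L^q}\lesssim1,\qquad\|f\|_{\cL^q}+\|g\|_{\cL^q}\lesssim\delta(z)^{1-1/q}.
\end{equation}
We use only these bounds, so by Lemma \ref{lem:closed} we may assume $\dbar f=0$. Let $\alpha$ solve \eqref{system} and let $u=\dbar^*\alpha$. Since $f$ or $g$ may be taken to be zero, it suffices to estimate $u-g=Kf-Bg$ at $z$. If $\delta(z)$ is bounded below, this follows from interior estimates for $\dbar(u-g)=f$.

Otherwise, put $d_k=2^k\delta(z)/c$, and let $n\ge0$ be the least integer such that $d_{n+1}$ is not curved. Then $n\lesssim\log(1/\delta(z))$, Lemma \ref{lem:kerzman} applies at each of the scales $d_0,\dots,d_n$, and
\begin{equation}\label{flatscale}
\tau(d_n)\gtrsim d_n^{1/(m+1)}\ge\delta(z)^{1/(m+1)}.
\end{equation}

For $0\le k\le n$, let $\|\cdot\|_k$ be the $L^2$ norm on $D_{d_k}$ with respect to $dV/|Q_{d_k}|$. Let $u_k$ be $u$ minus its Bergman projection on $D_{d_k}$. In the rescaled coordinates, the coefficients of $f$ are $O(|f|)$. H\"ormander's estimate in these coordinates and H\"older's inequality give
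\[ \|u_k\|_k\lesssim\|f\|_k+\|g\|_k\lesssim\delta(z)^{-3/q}. \]
Since $u_k$ is orthogonal to the holomorphic functions, the dual form of H\"ormander's estimate provides a vector field $\alpha^k$ such that $(u_k,\alpha^k)$ satisfies \eqref{weakdiv} on $D_{d_k}$ and $\big\||\alpha^k|_{d_k}\big\|_k\lesssim\|u_k\|_k$. We decompose
\[ u-g=(u_0-g)+\sum_{k<n}(u_{k+1}-u_k)+(u-u_n). \]

Since $\dbar(u_0-g)=f$ and $q>4$, the interior estimate at scale $d_0$ gives $|(u_0-g)(z)|\lesssim\delta(z)^{-3/q}$.

The function $u_{k+1}-u_k$ is holomorphic on $D_{d_k}$ and satisfies \eqref{weakdiv} there with $\alpha^{k+1}-\alpha^k$. By Lemma \ref{lem:kerzman}, its value at $z$ is also $O(\delta(z)^{-3/q})$.

Finally, let $d=d_n$. The function $u-u_n$ is holomorphic on $D_d$ and satisfies \eqref{weakdiv} with $\alpha-\alpha^n$. Since $\frac{q-2}{q-1}<1$, H\"older's inequality, Theorem \ref{thm:dual} and \eqref{datanorms} give
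\[ \frac1{|Q_d|}\int_{D_d}|\alpha|_*\,dV\le\frac{\big\||\alpha|_*\big\|_{\cL^q}}{|Q_d|}\Big(\int_{D_d}\delta^{-\frac{q-2}{q-1}}dV\Big)^{1/q'}\lesssim\frac{\delta(z)^{1-1/q}}{|Q_d|^{1/q}\,d^{1-2/q}}\lesssim\delta(z)^{-2/q}. \]
By Lemma \ref{lem:kerzman}, \eqref{rescaled} and \eqref{flatscale}, the three estimates add up to
\[ |(u-g)(z)|\lesssim\delta(z)^{-3/q}\log\frac1{\delta(z)}+\delta(z)^{-2/q-1/(m+1)}. \]
Taking $q$ and $m$ large proves the first assertion. The second follows by taking the supremum over $g$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $T$ be one of $N,K,K^*,B$. If $\psi\in W^2(\Omega)$ has compact support, then $N\Delta\psi=-4\psi$ for forms and $B\Delta\psi=0$ for functions. Therefore
\begin{equation}\label{TDelta}
T\Delta\psi=P\psi,
\end{equation}
where $P$ is a differential operator of order at most one with constant coefficients.

For $j\ge0$, let $S_j=\{2^{-j-1}<\delta\le2^{-j}\}$, and let $\theta_j$ be a standard radial mollifier of radius $2^{-j-3}$. Given $h$, put $h_j=(\one_{S_j}h)*\theta_j$. If $\Gamma$ is the fundamental solution of $\Delta$, then $\Gamma-\Gamma*\theta_j$ is supported in the ball of radius $2^{-j-3}$ and has $W^{1,1}$ norm $O(2^{-j})$. So \eqref{TDelta} gives
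\begin{equation}\label{mollify}
\|T(\one_{S_j}h)-Th_j\|_{L^p}\lesssim2^{-j}\|h\|_{L^p},\qquad2\le p\le\infty .
\end{equation}

\medskip\noindent{\it (i) Estimates without loss.}
By duality, it suffices to prove that $T=N$ and $T=K^*$ are bounded on $L^p$ for $2<p<\infty$. Fix a large integer $k$, and let
\[ A_{ij}h=\one_{S_i}\,\delta^k\nabla^kTh_j . \]
Exact regularity gives $\|A_{ij}\|_{L^2\to L^2}\lesssim2^{-k(i-j)}$. Next, $\Delta Th_j$ equals $-4h_j$ or $-4\dbar h_j$. Interior estimates and Theorem \ref{thm:Lp} thus give $\|\delta^k\nabla^kTh_j\|_{\cL^q}\lesssim\|\one_{S_j}h\|_{\cL^q}$ for $2<q<\infty$. Hence
\[ \|A_{ij}\|_{L^q\to L^q}\lesssim2^{(i-j)(1-2/q)}. \]
For $i\le j$, take $q=p$. For $i>j$, interpolate between $L^2$ and $L^{2p}$. If $k$ is large enough, both cases give $\|A_{ij}\|_{L^p\to L^p}\lesssim2^{-\gamma|i-j|}$ for some $\gamma>0$.

Let $h$ have compact support, and let $U=\sum_jTh_j$. This sum is finite, and $U\in C^\infty(\bar\Omega)$. Since $A_{ij}h$ depends only on $\one_{S_j}h$, Young's inequality in $\ell^p$ gives $\|\delta^k\nabla^kU\|_{L^p}\lesssim\|h\|_{L^p}$. By Hardy's inequality,
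\[ \|U\|_{L^p}\lesssim\|\delta^k\nabla^kU\|_{L^p}+\|U\|_{L^2}\lesssim\|h\|_{L^p}. \]
Together with \eqref{mollify} and density, this proves (i).

\medskip
From now on, $T$ is $B$ or $K$.

\begin{lemma}\label{lem:layer}
Let $0<t\le1$. Suppose that $h\in C^\infty(\bar\Omega)$ is supported in $\{\delta\le2t\}$ and that $\|h\|_{C^k}\le C_kt^{-k}$ for all $k$. Then $\|Th\|_{C^l(\bar\Omega)}\lesssim t^{-l-\ve}$ for all $l\ge0$ and $\ve>0$.
\end{lemma}

\begin{proof}
Exact regularity and Sobolev embedding give $\|Th\|_{C^k}\lesssim t^{-k-3}$. So we may assume that $t$ is small and $\ve<1$. Put $R=t^{1+\ve}$. If $\delta(z)\ge R$, then $|h|\lesssim t^{-\ve}\delta(z)/(\delta(z)+\delta)$, and Theorem \ref{thm:kernel} gives $|Th(z)|\lesssim t^{-3\ve}$.

Each $y\in\bar\Omega$ lies within $4R$ of the center of a ball of radius $R$ contained in $\{\delta\ge R\}$. Take $k>\max\{l,3/\ve\}$. On that ball, the Taylor polynomial of $Th$ at $y$ of degree $k-1$ differs from $Th$ by $O(R^kt^{-k-3})=O(1)$. It is therefore $O(t^{-3\ve})$ there. Equivalence of norms on polynomials gives $|\nabla^lTh(y)|\lesssim R^{-l}t^{-3\ve}$. Since $\ve$ is arbitrary, the lemma follows.
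\end{proof}

\noindent{\it (ii) H\"older estimates.}
Let $\|h\|_{\Lambda^s}\le1$. Extend $h$ to $\C^2$ and take its Littlewood--Paley decomposition. This gives $h=h'+\sum_{j\ge1}\Delta\psi_j$, where $h'$ is bounded in every $C^k$ and $\|\psi_j\|_{C^k}\lesssim2^{j(k-2-s)}$. Choose $\chi_j\in C^\infty_c(\Omega)$ equal to $1$ on $\{\delta\ge2^{-j}\}$, with $\|\chi_j\|_{C^k}\lesssim2^{jk}$. By \eqref{TDelta},
\[ T\Delta\psi_j=P(\chi_j\psi_j)+T\Delta\big((1-\chi_j)\psi_j\big). \]
Lemma \ref{lem:layer} with $t=2^{-j}$ applies to $2^{js}\Delta((1-\chi_j)\psi_j)$. Hence $\|T\Delta\psi_j\|_{C^l}\lesssim2^{j(l-s+\ve)}$ for all $l$, and the sum over $j$ is bounded in $\Lambda^{s-\ve}$. The same is true of $Th'$, by exact regularity.

\medskip\noindent{\it (iii) Bounded data.}
Let $|h|\le1$ and $z\in S_i$. Theorem \ref{thm:kernel} gives $|T(\one_{\{\delta\le2^{-i}\}}h)(z)|\lesssim2^{\ve i}$. For $j<i$, \eqref{mollify} and Lemma \ref{lem:layer} give $|T(\one_{S_j}h)|\lesssim2^{\ve j}$. Summing, we get $|Th(z)|\lesssim\delta(z)^{-\ve}$.

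Thus $T$ maps $L^\infty$ to $L^{\tilde p}$ for every finite $\tilde p$. Interpolation with $L^2$ gives $T:L^p\to L^{\tilde p}$ for $p\ge2$ and $\tilde p<p$. For $p<2$, we use duality if $T=B$ and part (i) if $T=K$. \qed

\appendix
\section{Weighted Estimates for the Dirichlet Problem}

The two lemmas below are standard. We include short proofs. Let $G$ be the inverse of $\Delta$ on $\Omega$ with Dirichlet boundary conditions. Let $\|\cdot\|$ be the norm of $L^p(\Omega,\delta^\gamma)$, where $1<p<\infty$ and $-1<\gamma<p-1$. This range includes $L^p$ and $\cL^p$.

\begin{lemma}\label{lem:dirichlet}
If $c=G(\dv F+h)$, then $\|\nabla c\|+\|c/\delta\|\lesssim\|F\|+\|\delta h\|$. The constant is uniform under small smooth perturbations of $\Omega$.
\end{lemma}

\begin{proof}
The Green function estimates of \cite{GW82} give
\[ \frac{|G(x,y)|}{\delta(x)\delta(y)}+\frac{|\nabla_yG(x,y)|}{\delta(x)}\lesssim k(x,y):=\frac1{|x-y|^3\,(|x-y|+\delta(x)+\delta(y))}. \]
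The kernel $k$ is symmetric. Summing over dyadic annuli about $x$ gives
\[ \int k(x,y)\,\delta(y)^{-t}\,dV(y)\lesssim\delta(x)^{-t},\qquad0<t<1 . \]
By Schur's test, $k$ defines a bounded operator on $L^p(\Omega,\delta^\gamma)$ whenever $\gamma=t(p-1)-t'$ with $t,t'\in(0,1)$. This bounds $c/\delta$. On a ball $Q$ of radius $\delta(x)/4$ about $x$, the interior Calder\'on--Zygmund estimate bounds $\|\nabla c\|_{L^p(Q)}$ by the norms of $c/\delta$, $F$ and $\delta h$ in $L^p(2Q)$. Summing over a Whitney covering completes the proof.
\end{proof}

\begin{lemma}\label{lem:closed}
For a $(0,1)$-form $f\in L^2$, let $f'$ be its orthogonal projection onto $\ker\dbar$. Then $Kf=Kf'$ and $\|f'\|+\|Nf-Nf'\|\lesssim\|f\|$.
\end{lemma}

\begin{proof}
On $(0,2)$-forms in $\C^2$, the $\dbar$-Neumann problem is the Dirichlet problem, so its solution operator is $N_2=-4G$. The Hodge decomposition gives $f-f'=\dbar^*N_2\dbar f$ and $N(f-f')=\dbar^*N_2^2\dbar f$, first for smooth $f$ and then by density. The second form is annihilated by $\dbar^*$, so $Kf=Kf'$. The estimates follow from Lemma \ref{lem:dirichlet}.
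\end{proof}

\end{document}
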